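\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\renewcommand\SS{\mathbb{S}}
\newcommand\PP{\mathcal{P}}
\newcommand\yy{\mathbf{y}}
\newcommand\va{\varepsilon}
\newcommand\step[1]{\smallbreak\underline{Step #1.}}

\begin{document}

\title[Sums of squares on surfaces]{The exponent of convergence for sums of
squares on real algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact nonsingular real algebraic surface, such as the sphere
$\SS^2$ or the torus $\mathbb T^2$. Let $E(n,k,X)$ be the worst error of the
$n$-th sum-of-squares relaxation on $X$ among polynomials of degree at most $k$
with values in $[0,1]$. We prove that for $k\ge6$ and every $\eta>0$,
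\[
c\,n^{-6}\le E(n,k,X)\le C_\eta\,n^{-6+\eta}\qquad\text{for all large } n.
\]
The Fang--Fawzi estimate on the sphere is $O(n^{-2})$.

We also obtain the optimal exponent in Reznick's theorem for ternary forms. If
$F$ is a positive definite form of degree $2k\ge6$ and
$\kappa=\max_{\SS^2}F/\min_{\SS^2}F$, then $(x_1^2+x_2^2+x_3^2)^rF$ is a sum of
squares for
\[
r\ge C_{k,\eta}\,\kappa^{1/6+\eta},
\]
and $1/6$ cannot be replaced by a smaller number.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\RR^N$ be a compact nonsingular real algebraic surface. This means
that $X$ is a nonempty compact real algebraic set which, near each of its
points, is the zero set of $N-2$ polynomials that vanish on $X$ and have
linearly independent gradients. We write $\Pi_n(X)$ for the restrictions to $X$
of real polynomials of degree at most $n$, and $\Sigma_n(X)$ for the cone of
finite sums of squares of elements of $\Pi_n(X)$. For a polynomial $f\ge0$ on
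$X$, put
\[
\va_n(f):=\inf\{\va\ge0\colon\ f+\va\in\Sigma_n(X)\}.
\]
By Schm\"udgen's theorem \cite{Schm}, every polynomial that is positive on $X$
lies in some $\Sigma_n(X)$, so $\va_n(f)\to0$. The number $\va_n(f-\min_Xf)$ is
the error at level $n$ of the sum-of-squares hierarchy \cite{Las} for minimizing
$f$ on $X$. The object of this paper is the worst-case error
\begin{equation}\label{def-E}
E(n,k,X):=\sup\{\va_n(f)\colon\ f\in\Pi_k(X),\ 0\le f\le1\ \text{on}\ X\}.
\end{equation}

On the sphere, the study of \eqref{def-E} goes back to Hilbert's 17th problem.
For a positive definite form $F$, let $\kappa(F)$ be the ratio of its maximum
to its minimum on the unit sphere. Reznick \cite{Rez95} proved that $|x|^{2r}F$
is a sum of squares when $r\ge C\kappa(F)$, with $C$ depending on the degree and
the dimension. Fang and Fawzi \cite{FF} improved this to $r\ge C\kappa(F)^{1/2}$,
which corresponds to an error $O(n^{-2})$. Bach and Rudi \cite{BR} obtained the
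same rate on the torus.

Much less has been known in the opposite direction. On a nonsingular surface,
Scheiderer \cite{Sch06} showed that each individual nonnegative polynomial is a
sum of squares, but the degrees cannot be bounded uniformly
\cite{Sch05,Rez05}. Polynomial lower bounds for other descriptions and sets were
found by Stengle \cite{St} and by Baldi and Slot \cite{BS}. The tightness of the
known rates is discussed as an open issue in the survey \cite{LS}. For recent
work on degree bounds, see \cite{Opt,ZG}. To our knowledge, the true exponent in
\eqref{def-E} has not been determined for any surface.

Our starting point is the method of Levin and Lubinsky \cite{LL} and of Dai,
Gorbachev and Tikhonov \cite{DGT} for Nikolskii constants. They magnify a
polynomial of degree $n$ at the scale $1/n$, pass to a limit on Euclidean space,
and carry Euclidean functions back to polynomials by localized approximation.
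Applied to sums of squares, this leads to the following result.

\begin{thm}\label{thm1}
Let $X$ be a compact nonsingular real algebraic surface, and let $k\ge6$.
\begin{enumerate}[\rm (i)]
\item We have $\displaystyle\liminf_{n\to\infty}n^6E(n,k,X)>0$.
\item For every $\eta>0$, we have $E(n,k,X)=O(n^{-6+\eta})$ as $n\to\infty$.
\end{enumerate}
In particular, $\log E(n,k,X)/\log n\to-6$.
\end{thm}

For $X=\mathbb T^2$, this is a quantitative Fej\'er--Riesz theorem. A positive
trigonometric polynomial $f$ of degree $k$ in two variables is a sum of squares
of trigonometric polynomials of degree at most
$C_{k,\eta}(\max f/\min f)^{1/6+\eta}$. For $X=\SS^2$, we obtain the following
statement.

\begin{thm}\label{thm2}
Let $k\ge3$ and $\eta>0$. For every positive definite ternary form $F$ of degree
$2k$, the form $|x|^{2r}F$ is a sum of squares whenever
$r\ge C_{k,\eta}\,\kappa(F)^{1/6+\eta}$. Conversely, there are such forms $F$,
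with $\kappa(F)$ arbitrarily large, for which $|x|^{2r}F$ is not a sum of squares
for any $r\le c_k\,\kappa(F)^{1/6}$.
\end{thm}

The number $6$ is the least degree of a nonnegative polynomial in two variables
that is not a sum of squares. In three variables that degree is $4$, and the
argument of Section 3 then excludes every exponent above $4$. Thus
Theorem~\ref{thm1}(ii) cannot follow from an estimate valid in all dimensions.

The main difficulty lies in the upper estimate. The decomposition of Fefferman
and Phong \cite{FP} (see also \cite{Bony}) removes zeros of order two by the
implicit function theorem. We must also remove clusters of zeros of order four,
uniformly over all the ways in which they can degenerate. This calls for a
version of Hilbert's theorem on ternary quartics that survives analytic
perturbation (Proposition \ref{prop-gram}). We prove it by placing a holomorphic
function between two roots of a resolvent cubic. If this were impossible,
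Chebyshev alternation would produce more zeros than the argument principle
allows. One configuration, in which the zeros lie near a small circle, needs a
separate argument by duality. Since we use compactness, our constants are not
explicit, and we do not know whether $\eta$ can be removed.

Several other ideas are borrowed. The choice of the local scale is that of
\cite{FP}. Approximating a smooth sum-of-squares decomposition by polynomials is
the strategy of \cite{BR}. Dilations of the Motzkin form appear in \cite{Rez05},
and Markov inequalities are used for lower bounds in \cite{St,BS}. A ternary
quartic is treated as a quartic in one variable in \cite{PS}.

Section 2 collects the lemmas. Parts (i) and (ii) of Theorem \ref{thm1} are
proved in Sections 3 and 4, the latter by means of
Proposition~\ref{prop-gram}, whose proof occupies Section 5.
Theorem~\ref{thm2} is deduced in Section 6.

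Below, $\PP_m$ is the space of real polynomials of degree at most $m$ in one
variable, $T_m$ is the Chebyshev polynomial, and $\yy=(1,y,y^2)^T$. Holomorphic
functions are real at real points unless stated otherwise. We fix $R$ with
$X\subset(-R,R)^N$.

\section{Preliminary lemmas}

We first record three known results.

\begin{lem}\label{lem-known}
\begin{enumerate}[\rm (i)]
\item \cite{BLMT} There is $C=C_X$ such that $|D_vP(x)|\le Cn\max_X|P|$ for every
polynomial $P$ of degree at most $n$, every $x\in X$, and every unit vector $v$
tangent to $X$ at $x$.
\item \cite{Jak,CLR} A real symmetric $3\times3$ matrix polynomial in one
variable that is positive semidefinite on $\RR$ equals $S^TS$ for a real
$6\times3$ matrix polynomial $S$.
\item \cite{Rel} If a monic polynomial depends analytically on $x$ near $0$ and
has only real roots for real $x$, then its roots are given by holomorphic
functions of $x$ near $0$.
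\end{enumerate}
\end{lem}

For a quartic $W=y^4+ay^2+by+c$ and $\mu\in\RR$, we have
\begin{equation}\label{ferrari}
W=\Bigl(y^2+\frac{a-\mu}2\Bigr)^2+\Bigl[\mu y^2+by+c-\frac{(a-\mu)^2}4\Bigr].
\end{equation}
The discriminant of the bracket is the resolvent cubic
\[
\Phi(\mu):=\mu^3-2a\mu^2+e\mu+b^2,\qquad e:=a^2-4c.
\]

\begin{lem}\label{lem-res}
If $W\ge0$ on $\RR$, then $\Phi$ has real roots $\mu_1\le0\le\mu_2\le\mu_3$, and
\begin{equation}\label{size}
|a|+|b|^{2/3}+|c|^{1/2}\le C(\mu_3-\mu_1).
\end{equation}
The bracket in \eqref{ferrari} is nonnegative on $\RR$ for every
$\mu\in[\mu_2,\mu_3]$. If $W>0$ on $\RR$, then $\mu_2<\mu_3$.
\end{lem}

\begin{proof}
Write $W=((y-s)^2+v^2)((y+s)^2+w^2)$ with $v,w\ge0$. Then
\[
a=v^2+w^2-2s^2,\qquad b=2s(v^2-w^2),\qquad c=(s^2+v^2)(s^2+w^2),
\]
and the roots of $\Phi$ are $-4s^2$, $(v-w)^2$ and $(v+w)^2$. If
$\mu\in[\mu_2,\mu_3]$ and $\mu>0$, the bracket is nonnegative because
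$\Phi(\mu)\le0$. If $\mu=\mu_2=0$, it equals $4s^2v^2$. The other assertions are
read off from the formulas.
\end{proof}

Next we need Chebyshev's alternation theorem for a strip.

\begin{lem}\label{lem-alt}
Let $\varphi<\psi$ and $g$ be continuous on a compact interval $J$. For
$p\in\PP_{m-1}$, put
\[
V(p):=\max_J\max\{\varphi-g-p,\ g+p-\psi\}.
\]
Then $V$ attains its minimum. If the minimum is positive, the minimizer $p$ is
unique, and there are points $x_0<\dots<x_m$ at which $g+p$ takes the values
$\psi+V(p)$ and $\varphi-V(p)$ alternately.
\end{lem}

\begin{proof}
The function $V$ is continuous and coercive. If its minimum is positive, the
sets where the two values are taken are closed and disjoint. With fewer
alternations, some element of $\PP_{m-1}$ is negative on the first set and
positive on the second, and adding a small multiple of it decreases $V$. The
difference of two minimizers has weakly alternating signs at $m+1$ points, so it
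is zero.
\end{proof}

We call the points $x_i$ an \emph{alternance}, and we call each of them
\emph{high} or \emph{low} according to the value taken there. Between
consecutive points of an alternance, the graph of $g+p$ meets both $\varphi$
and $\psi$.

\begin{lem}\label{lem-path}
Let $m\ge2$. For $\nu=1,2,\dots$, let $\varphi_\nu<\psi_\nu$ be continuous on
$[-1,1]$, and let $g_{\nu,t}(x)$ be continuous in $(t,x)\in[0,1]\times[-1,1]$.
Assume that, uniformly,
\[
\varphi_\nu\to\min\{0,x^m\},\qquad \psi_\nu\to\max\{0,x^m\},\qquad
g_{\nu,t}\to tx^m.
\]
Then there are $t_\nu\in[0,1]$ and $p_\nu\in\PP_{m-1}$, with $p_\nu\to0$, such
that for large $\nu$ the function $g=g_{\nu,t_\nu}+p_\nu$ has one of the
following properties:
\begin{enumerate}[\rm (a)]
\item $\varphi_\nu\le g\le\psi_\nu$ on $[-1,1]$;
\item $g>\psi_\nu$ at some point, and the number of distinct zeros of
$(g-\varphi_\nu)(g-\psi_\nu)$ is at least $2m+2$ if $t_\nu\in\{0,1\}$, and at
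least $2m+3$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p_{\nu,t}$ be a minimizer in Lemma \ref{lem-alt} for $g_{\nu,t}$. Since
$V(p_{\nu,t})\le V(0)\le o(1)$, these polynomials are bounded and each of their
limit points is $O(x^m)$ at $0$. Hence $p_{\nu,t}\to0$ uniformly in $t$.

Fix a large $\nu$, and suppose that (a) fails for every $t$. By uniqueness,
$p_{\nu,t}$ is continuous in $t$. Let $I_+$ and $I_-$ be the sets of $t$ that
admit an alternance $x_0<\dots<x_m$ with $x_m$ high and low, respectively. These
sets are closed and cover $[0,1]$.

Suppose that $t\in I_+$ and $t\le1/2$, and let $g=g_{\nu,t}+p_{\nu,t}$. Then
$g(1)<\psi_\nu(1)$. If $m$ is even, $x_0$ is high and $g(-1)<\psi_\nu(-1)$. If
$m$ is odd, $x_0$ is low and $g(-1)>\varphi_\nu(-1)$. So
$(g-\varphi_\nu)(g-\psi_\nu)$ has a zero to the left of $x_0$ and a zero to the
right of $x_m$, besides $2m$ zeros between them. The same holds if $t\in I_-$
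and $t\ge1/2$. This gives (b) when $0\in I_+$ or $1\in I_-$.

Otherwise $0\in I_-$ and $1\in I_+$, so some $t$ lies in both sets. For this $t$
there is an alternance of $m+2$ points, with $2m+2$ zeros between them. The
preceding paragraph applies either to its first $m+1$ points or to its last
$m+1$ points, and gives one more zero.
\end{proof}

The last lemma is a Fej\'er--Riesz factorization on a small circle, with a bound
for the coefficients.

\begin{lem}\label{lem-FR}
Let $R_0\ge1$ and $0<\tau\le R_0$. Let $P(x,y)$ be a real polynomial of degree at
most $5$ whose coefficients are bounded by $1$. If $P\ge0$ on the circle
$x^2+y^2=\tau^2$, then $P=|h|^2$ on this circle, where $h=h_0(x)+h_1(x)y$ is a
complex polynomial of degree at most $5$ whose coefficients are bounded by
$C(R_0)\tau^{-1/2}$.
\end{lem}

\begin{proof}
Put $x\pm iy=\tau w^{\pm1}$ and $\Lambda=2R_0/\tau$. Then $P$ becomes a Laurent
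polynomial in $w$, with $|P|\le C$ for $|w|=\Lambda$. We may assume that it is
not zero. By the Fej\'er--Riesz theorem, $P(w)=h(w)\overline{h(1/\bar w)}$ with
$\deg h\le5$.

Let $M_\pm$ be the geometric means of $|h|$ on the circles
$|w|=\Lambda^{\pm1}$. Then $M_+M_-\le C$ and $1\le M_+/M_-\le\Lambda^{10}$.
Replacing $h$ by $w^{-l}h$ for a suitable $0\le l\le5$, we arrange that
$\Lambda^{-1}\le M_+/M_-\le\Lambda$. Thus $M_\pm\le C\Lambda^{1/2}$. The
coefficients of a polynomial of degree at most $5$ are bounded by $2^5$ times
its geometric mean on the unit circle. Hence the coefficient of $w^j$ in $h$ is
at most $C\Lambda^{1/2-|j|}$ in modulus. Now substitute
$w^{\pm1}=(x\pm iy)/\tau$ and replace $y^2$ by $\tau^2-x^2$.
\end{proof}

\section{Proof of Theorem \ref{thm1}: lower estimate}

After a rigid motion, we may assume that $0\in X$ and that $z=(x_1,x_2)$ is a
local coordinate on $X$ at $0$, with inverse $z\mapsto x(z)$. The Motzkin
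polynomial
\[
\mathcal M(z)=x_1^4x_2^2+x_1^2x_2^4-3x_1^2x_2^2+1
\]
is nonnegative and is not a sum of squares. Theorem \ref{thm1}(i) follows by
applying the next proposition to $f_\lambda=\lambda^6\mathcal M(z/\lambda)$.

\begin{prop}\label{prop-low}
Let $f_\lambda$, $0<\lambda\le1$, be polynomials with
$0\le f_\lambda(x)\le C(\lambda+|x|)^6$ on $X$. Assume that
$\lambda^{-6}f_\lambda(x(\lambda z))\to\mathcal M(z)$ locally uniformly as
$\lambda\to0$. Then
\[
\liminf_{n\to\infty}\,n^6\sup_\lambda\va_n(f_\lambda)>0.
\]
\end{prop}

\begin{proof}
Suppose not. Along a subsequence, we can choose $s_n\to0$ so slowly that, with
$\lambda=s_n/n$,
\[
f_\lambda+\va=|P|^2\ \ \text{on }X,\qquad \va=o(\lambda^6),
\]
where $P$ is a vector of polynomials of degree at most $n$. In particular,
$|P(x)|\le Cn^{-3}(1+n|x|)^3$ on $X$. Put $m=2n+1$ and
\[
\phi(x):=\prod_{i=1}^N\Bigl(\frac{T_m(x_i/R)}{mx_i/R}\Bigr)^3 .
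\]
Since $T_m(t)=\pm\sin(m\arcsin t)$, we have $|\phi(x)|\le C(1+n|x|)^{-3}$ on $X$,
and $\phi(x)^2\to1$ when $|x|=O(\lambda)$. Thus $\phi P$ has degree $O(n)$, and
$|\phi P|\le Cn^{-3}$ on $X$.

By Cramer's rule, the coordinate fields of $X$ near $0$ are $V_i/\Delta$,
$i=1,2$. Here $\Delta$ is a polynomial with $\Delta(0)\ne0$, and the $V_i$ are
polynomial vector fields tangent to $X$. We apply Lemma \ref{lem-known}(i) four
times to $\langle\phi P,v\rangle$, for unit vectors $v$. This shows that the
fourth derivatives of $(\phi P)(x(z))$ have norm $O(n)$ near $0$.

Now magnify, setting $G_n(z):=\lambda^{-3}(\phi P)(x(\lambda z))$. On bounded
sets, $|G_n|^2\to\mathcal M$, and the fourth derivatives of $G_n$ are
$O(n\lambda)=O(s_n)$. So the cubic Taylor polynomials $Q_n$ of $G_n$ at $0$ also
satisfy $|Q_n|^2\to\mathcal M$. The cone of sums of squares of cubics is closed,
and we have reached a contradiction.
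\end{proof}

\section{Proof of Theorem \ref{thm1}: upper estimate}

For $A\ge1$, let $\mathcal W_A$ be the class of functions
\[
W(x,y)=y^4+a(x)y^2+b(x)y+c(x)
\]
such that $a,b,c$ are real power series with coefficients bounded by $A$, and
$W\ge0$ on $(-1,1)\times\RR$. The upper estimate rests on the following
proposition.

\begin{prop}\label{prop-gram}
For each $A\ge1$ and each even $K\ge6$, there is a constant $C$ with the
following property. If $W\in\mathcal W_A$ and $0<\delta\le1$, then
\begin{equation}\label{gram}
W(x,y)+\epsilon(x)=\yy^TM(x)\yy,\qquad x\in\CC,\quad |x|<\delta/C,
\end{equation}
where $M$ is a holomorphic symmetric matrix that is positive semidefinite for
real $x$, and
\[
\|M(x)\|\le C,\qquad |\epsilon(x)|\le C\bigl(\delta^6+|x/\delta|^K\bigr).
\]
\end{prop}

We postpone its proof to Section 5 and first derive a local statement in two
variables.

\begin{lem}\label{lem-loc}
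For each $A\ge1$ and $\eta>0$, there is a constant $C$ with the following
property. Let $f$ be a real power series in two variables with coefficients
bounded by $A$, let $f\ge0$ on $(-1,1)^2$, and let $0<\delta\le1$. Then there
are holomorphic functions $g_1,\dots,g_6$ on the complex bidisc of radius
$\delta^{1+\eta}/C$ about $0$ such that
\[
|g_j|\le C,\qquad \Bigl|f-\sum_jg_j^2\Bigr|\le C\delta^6 .
\]
\end{lem}

\begin{proof}
Let $\rho\ge\delta$ be the least number for which the coefficients of
$\rho^{-6}f(\rho\,\cdot)$ are bounded by $A$. Then $\rho\le1$. If $\rho=\delta$,
take $g_j=0$. Otherwise, replace $(f,\delta)$ by
$(\rho^{-6}f(\rho\,\cdot),\delta/\rho)$. This is legitimate because
$\rho(\delta/\rho)^{1+\eta}\ge\delta^{1+\eta}$. Now some coefficient of order at
most $5$ has modulus $A$. Such functions form a compact family, so it suffices
to treat all $f$ near one member $f_*$.

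Since $f_*\ge0$, its order at the origin is $0$, $2$ or $4$. After a rotation,
$f_*(0,y)$ has the same order. By the Weierstrass preparation theorem, for all
$f$ near $f_*$ we have
\[
f(x,y)=U(x,y)\,W\bigl(x,y-\chi(x)\bigr)
\]
on a fixed bidisc. Here $W$ is monic in $y$ of degree $0$, $2$ or $4$, with
vanishing second coefficient. The functions $U$, $1/U$, $\chi$ and the
coefficients of $W$ are uniformly bounded, and $U>0$ at real points. All roots
of $W(x,y-\chi(x))$ lie in the bidisc, so $W\ge0$ for small real $x$ and all
real $y$.

Choose an even $K\ge\max\{6,6/\eta\}$. In degree $4$, Proposition
\ref{prop-gram} gives \eqref{gram} after a fixed dilation of $x$. If $W=1$ or
$W=y^2+c(x)$, then \eqref{gram} holds with $\epsilon=0$ and a diagonal $M$.

Let $M_0$ be the Taylor polynomial of $M$ of degree $K-1$. By Cauchy's
estimates, $\|M-M_0\|\le C'|x/\delta|^K$ for $|x|\le\delta/(2C)$, and
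$\|M_0\|\le C'|x/\delta|^K$ for $|x|\ge\delta/(2C)$. Hence
$M_0+C'(x/\delta)^KI$ is positive semidefinite on $\RR$. By Lemma
\ref{lem-known}(ii), it equals $S^TS$. The matrix $S$ has degree at most $K/2$
and is bounded on $[-\delta,\delta]$, so it is bounded for complex
$|x|\le\delta$.

Let $g_j$ be the components of $\sqrt U\,S(x)\yy$, with $y$ replaced by
$y-\chi(x)$ in $\yy$. Then $f-\sum g_j^2=O(\delta^6+|x/\delta|^K)$, which is
$O(\delta^6)$ when $|x|\le\delta^{1+\eta}/C$.
\end{proof}

We now prove Theorem \ref{thm1}(ii). Let $f\in\Pi_k(X)$ with $0\le f\le1$. Since
$\Pi_k(X)$ has finite dimension, we may represent $f$ by a polynomial of degree
at most $k$ with uniformly bounded coefficients. Put
\[
\delta=n^{-1/(1+2\eta)},\qquad \delta'=\delta^{1+\eta}.
\]

\step1 We show that on a neighborhood of the cube $[-R,R]^N$,
\begin{equation}\label{smooth}
f+C_0\delta^6=\sum_jG_j^2+\sum_ih_ia_i .
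\end{equation}
Here the $h_i$ are finitely many fixed polynomials vanishing on $X$, there are
$O(\delta'^{-2})$ functions $G_j$, and
$|\partial^\alpha G_j|+|\partial^\alpha a_i|\le C_\alpha\delta'^{-|\alpha|}$ for
every $\alpha$.

Near a point of $X$, take an analytic chart $(z,h_1,\dots,h_{N-2})$ of $\RR^N$
in which $X=\{h=0\}$. Then $f(z,h)=f(z,0)+\sum h_ia_i$, where the $a_i$ have
bounded derivatives. After a fixed dilation, Lemma \ref{lem-loc} applies to
$f(\cdot,0)$ about every point $z$ of a smaller chart, with one constant. For
$C_0$ large, the function $f(\cdot,0)+C_0\delta^6-\sum g_j^2$ has positive real
part on the bidisc, so it has a holomorphic square root. Thus
$f(\cdot,0)+C_0\delta^6$ is a sum of seven squares of bounded holomorphic
functions on each bidisc of radius $\delta'/C$. A smooth partition
$\sum\chi_l^2=1$ at this scale and Cauchy's estimates give \eqref{smooth} in the
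chart.

Near a point outside $X$, some polynomial $h$ vanishing on $X$ has no zeros, and
we write $f+C_0\delta^6=h\cdot(f+C_0\delta^6)/h$. A fixed finite partition of
unity by squares joins these representations.

\step2 We pass to polynomials.

Note that $n\delta'=n^{\eta/(1+2\eta)}$. By Jackson's theorem, there are
polynomials $p_j,q_i$ of degree at most $n$ that approximate $G_j,a_i$ on the
cube with error $O(n^{-\ell})$, for any prescribed $\ell$. So for large $n$ the
polynomial
\[
D:=f+C_0\delta^6-\sum_jp_j^2-\sum_ih_iq_i
\]
has degree at most $2n$, and we may arrange that $|D|\le Cn^{-N-6}$ on the cube.
Expand it as $D=\sum d_\alpha T_\alpha$, where
$T_\alpha=\prod_iT_{\alpha_i}(x_i/R)$. Then $\sum|d_\alpha|=O(n^{-6})$.

By Schm\"udgen's theorem, each $1-x_i^2/R^2$ lies in $\Sigma_{n_0}(X)$ for a
fixed $n_0$. Also, $1-T_l(t)^2$ is the product of $1-t^2$ and a square. By
telescoping, $1-T_\alpha^2\in\Sigma_{2n+n_0}(X)$. The same is then true of
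\[
2(1\pm T_\alpha)=(1\pm T_\alpha)^2+(1-T_\alpha^2),
\]
and hence of $D+\sum|d_\alpha|$. On $X$ we have $f+C_0\delta^6=\sum p_j^2+D$.
Therefore
\[
E(2n+n_0,k,X)\le Cn^{-6/(1+2\eta)} .
\]
Since $E$ is nonincreasing in $n$ and $\eta$ is arbitrary, the proof is
complete. \hfill$\Box$

\section{Proof of Proposition \ref{prop-gram}}

It is enough to show that every sequence of pairs $(W,\delta)$ has a subsequence
along which \eqref{gram} holds with one constant. We omit the index of the
sequence and pass to subsequences freely. Limits and the symbols $O$, $o$ refer
to this index, and convergence of functions is locally uniform.

We write $\Phi(x,\mu)$ and $\mu_i(x)$ for the objects of Lemma \ref{lem-res}
attached to $W(x,\cdot)$. A function $\mu(x)$ is \emph{admissible} on a real
interval if $\mu_2\le\mu\le\mu_3$ there. By \eqref{ferrari}, a bounded
holomorphic function that is admissible at real points gives \eqref{gram} with
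$\epsilon=0$. We may also add to $W$ a nonnegative function of $x$ that is
holomorphic and within the bound allowed for $\epsilon$.

\step1 Normalization.

For $\omega\in\{1,3/2\}$ and $0<\rho\le1$, consider the dilation
\[
W_{\rho,\omega}(x,y):=\rho^{-4\omega}W(\rho x,\rho^\omega y).
\]
Undoing it multiplies the entries of $M$ by nonnegative powers of $\rho$, and
the error by $\rho^{4\omega}$. Call the coefficient of $x^iy^j$
\emph{$\omega$-low} if $i+\omega j<4\omega$. Let $\rho(\omega)$ be the least
$\rho\ge\delta$ with $W_{\rho,\omega}\in\mathcal W_A$. If $\rho(\omega)>\delta$,
then an $\omega$-low coefficient of $W_{\rho(\omega),\omega}$ has modulus $A$.

Take $\rho=\rho(3/2)$. It suffices to treat the pair
$(W_{\rho,3/2},\delta/\rho)$, which we rename $(W,\delta)$. If $\delta$ stays
bounded away from $0$, we take $\mu=1$ in \eqref{ferrari} and add a large
constant. So let $\delta\to0$. Add $\delta^6+x^K$ to $W$, and increase $A$
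accordingly. Then $W>0$ at real points and $W\to W_*$. The limit satisfies
$W_*\ge x^K$ and has a nonzero $3/2$-low coefficient.

By Lemma \ref{lem-known}(iii), the roots of the resolvent $\Phi_*$ of $W_*$ form
three holomorphic \emph{branches} near $x=0$. Let $q$ be the order of vanishing
of $\mu_{3*}-\mu_{1*}$ at $0$; it is an integer. By \eqref{size}, the inequality
$q\ge2\omega$ would force all $\omega$-low coefficients of $W_*$ to vanish. Hence
$q\le2$.

\step2 We show that if $q\le1$, there is a bounded holomorphic $\mu$ on a fixed
disc which is admissible at real points. This step uses only that $W>0$,
$W\to W_*$ and $W_*\ge x^K$.

Let $q=0$. If $\mu_{2*}(0)<\mu_{3*}(0)$, a constant will do. Otherwise $\mu_1$
is a simple root near $x=0$, and we take $\mu=(\mu_2+\mu_3)/2=a-\mu_1/2$.

Let $q=1$. The branches vanish at $0$, and their slopes are not all equal. After
replacing $x$ by $-x$ if necessary, one branch $\gamma$ has a strictly smaller
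slope than the other two. Call these two $\alpha$ and $\beta$. They are the two
upper roots for $x>0$, so they are distinct, because $W_*>0$ there. Label them
so that $\alpha>\beta$ for small $x<0$, and let $m\ge1$ be the order of
$\beta-\alpha$.

For small $x>0$, the admissible interval of $W_*$ has endpoints $\alpha$ and
$\beta$. For small $x<0$, it is $[\alpha,\gamma]$. In both parities of $m$, it
follows that
\[
g:=\alpha+(-x)^{m+1}
\]
lies strictly inside this interval for small $x\ne0$. Moreover, $\Phi_*(x,g(x))$
vanishes at $0$ to order $(m+1)+m+1=2m+2$.

If $p\in\PP_m$ and $g+p$ is admissible for $W_*$ near $0$, then $p=0$. Indeed,
the condition for $x>0$ gives $p=t(\beta-\alpha)+O(x^{m+1})$ with $t\ge0$, and
the condition for $x<0$ gives $t\le0$.

Fix a small $r>0$. Apply Lemma \ref{lem-alt} on $[-r,r]$ with $\varphi=\mu_2$,
$\psi=\mu_3$ and the space $\PP_m$. By the preceding paragraph, the minimizers
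$p$ tend to $0$. Suppose that $g+p$ is not admissible. Then it has an alternance
of $m+2$ points, and it lies strictly between $\mu_2$ and $\mu_3$ at $\pm r$. So
$\Phi(x,g+p)$ has at least $2m+4$ zeros in $[-r,r]$. By Hurwitz's theorem, it
eventually has exactly $2m+2$ zeros in $|x|\le r$. Hence $\mu=g+p$ is eventually
admissible.

\smallbreak
From now on $q=2$. The branches are $\sigma_ix^2+O(x^3)$, where
$\sigma_1\le0\le\sigma_2\le\sigma_3$ and $\sigma_1<\sigma_3$.

We shall work on the annulus $\mathcal A=\{1/2<|x|<3\}$. For a Laurent series
$F$ on $\mathcal A$, let $[F]_+$ be the sum of its terms with nonnegative
powers. We write $\deg F\le j$ if $F$ has no powers above $j$. Two elementary
facts will be used.
\begin{enumerate}[\rm (F1)]
\item If $\deg F\le j$, then $F$ has winding number at most $j$ on each circle
$|x|=r$ in $\mathcal A$ on which it has no zeros. This is the argument principle
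for the exterior of the circle.
\item If $F=\kappa x^j(1+o(1))$ on $\mathcal A$, where $\kappa>0$ may vary along
the sequence, then $u:=\exp[\log(F/\kappa x^j)]_+$ is holomorphic and zero-free
in $|x|<3$. Moreover, $u\to1$ and $\deg(F/u-\kappa x^j)\le j-1$.
\end{enumerate}

\step3 The case $\sigma_1<\sigma_2$.

Let $\alpha_*,\beta_*$ be the two upper branches, labeled so that
$\beta_*-\alpha_*=\kappa_0x^m+\cdots$ with $\kappa_0>0$. Here $2\le m<\infty$.
Let $\varrho\ge\delta$ tend to $0$ so slowly that, for $|x|\le3\varrho$, the
roots of $\Phi$ differ from those of $\Phi_*$ by $o(\varrho^m)$. Pass to
$W_{\varrho,1}$. This replaces each root $\mu(x)$ by
$\varrho^{-2}\mu(\varrho x)$, and we rescale $\alpha_*,\beta_*$ in the same way.
Put $\kappa=\kappa_0\varrho^{m-2}$.

On $\mathcal A$, the roots of $\Phi$ are now holomorphic functions
\[
\alpha=\alpha_*+o(\kappa),\qquad \beta=\beta_*+o(\kappa),\qquad
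\gamma\to\sigma_1x^2 .
\]
Take $u$ from (F2) for $F=\beta-\alpha$, and put
\[
\ell_t:=u[\alpha/u]_++t\kappa ux^m,\qquad 0\le t\le1 .
\]
Since $\ell_0-\alpha_*=u[(\alpha-\alpha_*)/u]_+=o(\kappa)$, Lemma \ref{lem-path}
applies to
\[
\varphi=\frac{\mu_2-\ell_0}{\kappa u},\qquad
\psi=\frac{\mu_3-\ell_0}{\kappa u},\qquad g_t=tx^m .
\]
With the $t$ and $p$ that it provides, set $\mu=\ell_t+\kappa up$. By
construction,
\begin{equation}\label{degs}
\begin{aligned}
&\deg\frac{\mu-\alpha}u\le m,&&\text{and }\le m-1\text{ if }t=0,\\
&\deg\frac{\mu-\beta}u\le m,&&\text{and }\le m-1\text{ if }t=1.
\end{aligned}
\end{equation}
Also, $\mu-\gamma=(\sigma-\sigma_1)x^2+o(1)$ with $\sigma\in[\sigma_2,\sigma_3]$,
so this function has winding number $2$.

Suppose that alternative (b) holds. Then $\Phi(x,\mu(x))$ is not identically
zero. On $\mathcal A$ it equals $(\mu-\alpha)(\mu-\beta)(\mu-\gamma)$. Apply (F1)
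on a circle of radius between $1$ and $2$ that avoids its zeros. We find that it
has at most $2m+2$ zeros in $[-1,1]$, and at most $2m+1$ if $t\in\{0,1\}$. This
contradicts (b). So $\mu$ is admissible on $[-1,1]$. It is bounded and
holomorphic in $|x|<2$, and $\varrho\ge\delta$, so \eqref{gram} follows.

\step4 The case $\sigma_1=\sigma_2=0$.

Suppose first that $\rho:=\rho(1)>\delta$. The limit of $W_{\rho,1}+x^K$ has a
nonzero $1$-low coefficient, so its order $q$ is at most $1$. Step 2 applies to
this sequence. Undoing the dilation gives \eqref{gram}, with the additional
error $\rho^4(x/\rho)^K\le(x/\delta)^K$.

We may therefore assume that $\rho(1)=\delta$, and we rename $W_{\delta,1}$ as
$W$. The terms of $W$ of total degree $j\ge4$ now have coefficients
$O(\delta^{j-4})$. Hence $W$ converges on $\CC^2$ to a quartic polynomial, whose
leading form is $(y^2+\sigma_3x^2/4)^2$. Our task has become to prove
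\eqref{gram} on a fixed disc, with an error $O(\delta^2)$. Put
\[
\theta:=\max_{x\in\CC,\ |x|\le1}\bigl(|b(x)|+|e(x)|\bigr)=O(1).
\]
The case $\theta=O(\delta)$ is left to Step 5. Here we assume that
$\theta/\delta\to\infty$.

Then $b/\theta$ and $e/\theta$ converge to polynomials $b_\infty$ and $e_\infty$
of degrees at most $3$ and $4$, not both zero. Outside a fixed disc, the limit
of $\Phi$ has a simple holomorphic root $\beta_\infty=\sigma_3x^2+O(|x|)$. Let
$\beta$ be the root of $\Phi$ that tends to it, and let $\alpha,\gamma$ be the
other two. We have
\[
\alpha\gamma=-\frac{b^2}\beta,\qquad
\alpha+\gamma=\frac e\beta+\frac{b^2}{\beta^2}.
\]
Hence, with $\theta_\infty=\lim\theta$,
\[
\frac{(\alpha-\gamma)^2}{\theta^2}\longrightarrow
\Bigl(\frac{e_\infty}{\beta_\infty}
+\theta_\infty\frac{b_\infty^2}{\beta_\infty^2}\Bigr)^2
+\frac{4b_\infty^2}{\beta_\infty}.
\]
The limit is meromorphic at infinity and is $O(|x|^4)$. For large real $x$, both
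of its terms are nonnegative, and they do not both vanish identically. So it is
asymptotic to a positive multiple of $x^{2j}$, for an integer $j\le2$.

Let $\varrho\to\infty$ slowly enough, with $\varrho\delta\to0$, and pass to
$\varrho^{-4}W(\varrho x,\varrho y)$. This function tends to
$(y^2+\sigma_3x^2/4)^2$. On $\mathcal A$, the roots of $\Phi$ are holomorphic and
satisfy
\[
\beta\to\sigma_3x^2,\qquad \alpha\to0,\qquad\gamma\to0,\qquad
\alpha-\gamma=\kappa x^j(1+o(1))
\]
for some $\kappa>0$. Take $u$ from (F2) for $F=\alpha-\gamma$. Put
$\ell_0=u[\alpha/u]_+$ and $\ell_1=u[\beta/u]_+$, and join these by the path
\[
\ell_t=\begin{cases}
\ell_0+t\sigma_3ux^2,&0\le t\le1/3,\\
\ell_1-(1-t)\sigma_3ux^2,&2/3\le t\le1,
\end{cases}
\]
extended affinely to $1/3\le t\le2/3$. Then $\ell_t\to t\sigma_3x^2$. Lemma
\ref{lem-path} applies with $m=2$ to
\[
\varphi=\frac{\mu_2-\ell_0}{\sigma_3u},\qquad
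\psi=\frac{\mu_3-\ell_0}{\sigma_3u},\qquad
g_t=\frac{\ell_t-\ell_0}{\sigma_3u}.
\]
Set $\mu=\ell_t+\sigma_3up$, so that $\mu=t\sigma_3x^2+o(1)$.

If $t\le1/3$, then $(\mu-\alpha)/u$ has degree at most $2$, and at most $1$ when
$t=0$. Since $j\le2$, the function $(\mu-\gamma)/u$ also has degree at most $2$.
If $t\ge1/3$, both functions have winding number $2$. Similarly, $(\mu-\beta)/u$
has winding number $2$ for $t\le2/3$. For $t\ge2/3$ it has degree at most $2$,
and at most $1$ when $t=1$.

Thus $\Phi(x,\mu(x))$, unless it is identically zero, has at most $6$ zeros in
$[-1,1]$, and at most $5$ if $t\in\{0,1\}$. This excludes alternative (b). So
$\mu$ is admissible on $[-1,1]$, and \eqref{gram} follows as in Step 3.

\step5 The case $\theta=O(\delta)$ of Step 4.

Here $W=(y^2+a/2)^2+by-e/4$, and $b,e$ are $O(\delta)$ on the unit disc. Replace
$a$ by its quadratic Taylor polynomial, whose leading coefficient tends to
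$\sigma_3/2>0$. After an affine change of variable $x\mapsto\xi$, which is
bounded and has a bounded inverse, we get
\begin{equation}\label{split}
W=Q^2+H+Z,\qquad Q=\xi^2+y^2-t_0,\qquad t_0=O(1).
\end{equation}
The polynomial $H$ has degree at most $5$ and coefficients $O(\delta)$. The term
$Z$ collects the terms of $W$ of degree at least $6$. Both are at most quadratic
in $y$, and the coefficients of $Z$ are holomorphic functions of $x$ that are
$O(\delta^2)$ on bounded sets. In particular,
\begin{equation}\label{almost}
Q^2+H\ge-O(\delta^2)\qquad\text{on every bounded subset of }\RR^2.
\end{equation}

Fix an interval $J$ that contains $0$ and the values of $\xi$ for
$-1\le x\le1$. Let $\mathcal C$ be the cone of polynomials $\yy^TM(\xi)\yy$,
where $M=(M_{ij})_{0\le i,j\le2}$ has degree at most $16$ and is positive
semidefinite on $J$. Since $M_{02}^2\le M_{00}M_{22}$ on $J$, the matrix $M$ is
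bounded in terms of the polynomial it represents. In particular, $\mathcal C$ is
closed.

For a large $C_1$, the function $Z+C_1\delta^2(1+y^2)$ is a positive
semidefinite quadratic form in $(1,y)$ when $-1\le x\le1$. So it remains to prove
that
\begin{equation}\label{goal}
Q^2+H-C_1\delta^2y^2+C\delta^2\in\mathcal C
\end{equation}
for a suitable $C$.

Let $L$ be a linear functional that is nonnegative on $\mathcal C$. We must show
that it is nonnegative on the polynomial in \eqref{goal}, with $C$ independent
of $L$. By adding a small multiple of a point evaluation and normalizing, we may
assume that $L(1)=1$ and $\tau^2:=L(\xi^2+y^2)>0$. Put $Q_0=\xi^2+y^2-\tau^2$.
Then $L(Q_0)=0$, and
\[
L(Q^2)=L(Q_0^2)+(\tau^2-t_0)^2.
\]
Positivity on $\mathcal C$ and the Cauchy--Schwarz inequality give
\[
|L(H)|+C_1\delta^2L(y^2)\le C_2\delta(1+\tau^2).
\]
If $(\tau^2-t_0)^2\ge C_2\delta(1+\tau^2)$, we are done. Otherwise $\tau=O(1)$
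and $(\tau^2-t_0)^2=O(\delta)$. By \eqref{almost}, the polynomial
\[
P:=H+(\tau^2-t_0)^2+C_3\delta^2
\]
is then nonnegative on the circle $Q_0=0$, and its coefficients are $O(\delta)$.

Lemma \ref{lem-FR} gives $h=h_0(\xi)+h_1(\xi)y$, with coefficients
$O(\sqrt{\delta/\tau})$, such that $P-|h|^2$ vanishes on the circle. This
difference is at most quadratic in $y$, so
\[
P=|h|^2+v(\xi)Q_0,
\]
where $v$ has degree at most $8$ and coefficients $O(\delta/\tau)$. Put
$\tilde v=v-v(0)$. We have $\tilde v^2\le C(\delta/\tau)^2\xi^2$ on $J$, and
$L(\xi^2)\le\tau^2$. Hence $L(\tilde v^2)\le C\delta^2$. Using $L(Q_0)=0$ once
more, we obtain
\begin{align*}
L(Q^2+H)+C_3\delta^2&=L(Q_0^2)+L(|h|^2)+L(\tilde vQ_0)\\
&\ge L\bigl((Q_0+\tilde v/2)^2\bigr)-L(\tilde v^2)/4\ \ge\ -C\delta^2 .
\end{align*}
Since $L(y^2)\le\tau^2=O(1)$, this proves \eqref{goal}. The error is
$O(\delta^2)$, which becomes $O(\delta^6)$ when the dilation of Step 4 is
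undone. Proposition \ref{prop-gram} is proved. \hfill$\Box$

\section{Proof of Theorem \ref{thm2}}

Let $F$ be a ternary form of degree $2k$, and let $n\ge k$. We claim that
\begin{equation}\label{equiv}
F\in\Sigma_n(\SS^2)\quad\Longleftrightarrow\quad
|x|^{2(n-k)}F\ \text{is a sum of squares}.
\end{equation}
The implication from right to left is clear. Conversely, let $F=\sum p_j^2$ on
$\SS^2$. Since $F$ is even, we may replace each $p_j^2$ by the sum of the squares
of the even and odd parts of $p_j$. Each part agrees on $\SS^2$ with a form of
degree $n$ or $n-1$. Multiplying the squares of the latter forms by $|x|^2$, we
obtain \eqref{equiv} by homogeneity.

Let $F$ be positive definite. By \eqref{def-E}, applied to
$(F-\min F)/\max F$, we have $F\in\Sigma_n(\SS^2)$ as soon as
$E(n,2k,\SS^2)<1/\kappa(F)$. The first assertion now follows from Theorem
\ref{thm1}(ii) and \eqref{equiv}.

For the second assertion, consider the nonnegative forms
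\[
F_\lambda=\bigl(x_1^4x_2^2+x_1^2x_2^4-3\lambda^2x_1^2x_2^2x_3^2
+\lambda^6x_3^6\bigr)|x|^{2k-6},\qquad 0<\lambda\le1 .
\]
They satisfy the hypotheses of Proposition \ref{prop-low} on $\SS^2$, with the
point $(0,0,1)$ taken as the origin. So there is $c>0$ such that, for every
large $n$ and some $\lambda$, the form $F=F_\lambda+cn^{-6}|x|^{2k}$ is not in
$\Sigma_n(\SS^2)$. On $\SS^2$, the minimum of $F_\lambda$ is $0$, and its maximum
lies between two positive constants. Thus $\kappa(F)$ is comparable to $n^6$,
while by \eqref{equiv} the form $|x|^{2r}F$ is not a sum of squares for any
$r\le n-k$. \hfill$\Box$

\end{document}
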